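\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newcommand{\Qb}{\overline{\bf Q}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cN}{{\cal N}}

\begin{document}

\title{Birational types of Weierstrass strata\footnote{2020 Mathematics
Subject Classification 14H55, 14H10, 14H30}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

In \cite{belyi}, Belyi characterizes the curves defined over $\Qb$ as the
coverings of the line with three branch points. Diaz, Donagi and Harbater
deduced in \cite{ddh} that each of them is birational to a Hurwitz space. The
search for a similar description in higher dimension, by means of moduli of
curves, goes back to Grothendieck (see \cite{braun}). We do not decide that
question for Hurwitz spaces, but we answer it for another classical family of
moduli spaces.

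All curves will be complex, smooth and projective. The Weierstrass semigroup of
a pointed curve consists of the pole orders of the functions which are regular
outside the point. For a numerical semigroup $S$ with $g$ gaps, let
$M^S\subset M_{g,1}$ be the locus of pointed curves with semigroup $S$. It is
locally closed and defined over ${\bf Q}$. Our main result determines the
birational types of the components of these strata.

\begin{theorem}
An irreducible complex variety is birational to an irreducible component of
some $M^S$ if and only if it is birational to a variety defined over $\Qb$. In
that case $S$ can be chosen with arbitrarily many gaps.
\end{theorem}

For $g\le 6$, Bullock proved in \cite{bullock} that $M^S$ is irreducible and,
with two possible exceptions, stably rational. Components of the expected
dimension were constructed in low codimension by Eisenbud and Harris \cite{eh}
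and by Pflueger \cite{pfl1}, who also found reducible strata \cite{pfl2}. In
Theorem~1 the variety is realized with no additional factor. This differs from
statements like Vakil's \cite{vakil}, which hold up to smooth morphisms and so
control neither the dimension nor the Kodaira dimension. For instance, every
abelian or Calabi--Yau variety over $\Qb$ is birational to a component. Any
fixed variety gives components of codimension $3g-O(1)$, whereas the bound $2g$
was tentatively conjectured in \cite{pfl1}.

The same construction shows that Weierstrass points count the parameters needed
to define a curve. The case of no parameters is an analogue of Belyi's theorem.

\begin{theorem}
The transcendence degree of the field of moduli of a curve $Y$ is the minimum
of $\dim_{(C,\tilde P)}M^S$, where $C$ runs over the finite coverings of $Y$ of
genus at least two, $\tilde P$ runs over the points of $C$, and $S$ is the
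semigroup of $(C,\tilde P)$.
\end{theorem}

The article is organized in four sections. In the first one we encode a field
in a curve $B$, using a variant of the von Staudt constructions of
\cite{mnev}, and we build a cyclic covering $C$ of $B$ from a graph of large
girth. The second section contains the main calculation, which concerns the
quadratic differentials on $C$. In the third we deduce that a deformation
preserving the semigroup preserves the whole construction. The idea that a
semigroup can force a covering is due to St\"ohr and Torres (see
\cite{torres}), and semigroups of cyclic coverings are also studied in
\cite{cpz}. In the last section we find the field of moduli of $C$ and finish
the proofs.

\section{Construction of the curves $B$ and $C$}

Fix a field $K\subset{\bf C}$, finitely generated over $\Qb$, with
transcendence basis $\xi_1,\dots,\xi_m$. Fix also a curve $Y_0$ with a function
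$x$ subject to the following condition.
\begin{itemize}
\item[$(*)$] The function $x$ has a single pole, whose order $\ell$ is odd and
is the least positive element of the semigroup at that point. The finite branch
values of $x$ lie in $K\setminus\{0,\pm1,\frac12\}$.
\end{itemize}
For Theorem~1 we will only need $Y_0={\bf P}^1$ and $\ell=1$.

A {\em relation} in a finite set $\Sigma\subset K$ is an identity
\begin{equation}\label{rel}
(a'-c)(b'-c)=(a''-c)(b''-c)\neq0,\qquad c\in\{0,1,\tfrac12\},
\end{equation}
among five elements of $\Sigma$, not necessarily distinct. A {\em solution} of
a list of relations is a map $\iota:\Sigma\to{\bf C}$, close to the inclusion,
which fixes $0$ and $1$ and preserves the listed identities.

\begin{enumerate}
\item[(1)]
{\em Every finite subset of $K$ lies in a finite set $\Sigma\subset K$,
containing $0,\pm1,\frac12$ and the $\xi_i$, with a list of relations whose
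solutions fix $-1$ and are determined by $\iota(\xi_1),\dots,\iota(\xi_m)$.}

{\bf Proof.} \quad
The relation $(-1)(-1)=1\cdot1$ forces $\iota(-1)=-1$. Then
$(-1-1)(\frac12-1)=(0-1)(0-1)$ forces $\iota(\frac12)=\frac12$. A product of
non-zero elements is preserved once we list $a\cdot b=1\cdot(ab)$, and a
product with a zero factor is always preserved. For $a\ne\frac12$ the relation
$$(a-\tfrac12)(0-\tfrac12)=(1-\tfrac12)\big((1-a)-\tfrac12\big)$$
forces $\iota(1-a)=1-\iota(a)$. If $a\neq0$, then $a+b=a(1-z)$ where
$az=(-1)b$. Thus we can force a given sum or product to be preserved by adding
finitely many relations and elements, and the images of the new elements are
determined by those of $a$ and $b$.

Each element $\eta$ of the given subset satisfies an equation $F(\xi,\eta)=0$
with integer coefficients and $\partial F/\partial\eta\ne0$. Apply the above to
a chain of sums and products which evaluates $F(\xi,\eta)$ from $\pm1$, $\xi$
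and $\eta$. Then $F(\iota\xi,\iota\eta)=0$, so $\iota\xi$ determines
$\iota\eta$ by the implicit function theorem. \quad $\Box$
\end{enumerate}

We choose $\Sigma$ containing generators of $K$, the finite branch values of
$x$ and, if $m>0$, the element $1-\xi_1$. Let $E$ be the elliptic curve
$y^2=x^3-x$, with origin $O$. For each listed relation (\ref{rel}) pick a
torsion point $\theta\in E$, put $a=x(\theta)$ and define $b\in K$ by
$$(a-c)(b-c)=(a'-c)(b'-c).$$
There are infinitely many choices, so we can make all the numbers $a,b$
distinct and outside $\Sigma$. Let $\Sigma'$ be $\Sigma$ together with these
numbers. We have $(x-a)(x-b)-(x-a')(x-b')=\gamma(x-c)$ with $\gamma\in K^*$,
and therefore
\begin{equation}\label{phi}
\varphi=\frac{(x-a)(x-b)}{\gamma(x-c)}\qquad\text{satisfies}\qquad
\varphi-1=\frac{(x-a')(x-b')}{\gamma(x-c)}.
\end{equation}
The pair $a'',b''$ gives a second function of this kind, proportional to the
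first. Call $\varphi_j$ all the functions so obtained, and choose distinct odd
primes $q_j$ not dividing $\ell$.

Let $B$ be the curve obtained from $Y_0$ by adjoining $y$ and the roots
$w_j=\varphi_j^{1/q_j}$. The degrees $\ell,2,q_j$ are pairwise coprime and each
of these coverings of the $x$-line is totally ramified at infinity. Hence $x$
has a single pole $P$ on $B$, of order $2n$, where $n=\ell\prod q_j$. The
projection $\rho:B\to E$ satisfies $\rho^*O=nP$.

\begin{enumerate}
\item[(2)]
{\em One has $h^0(B,2nP)=2$, and $h^0(B,\rho^*\tau)=1$ for every
$\tau\in E\setminus\{O\}$.}

{\bf Proof.} \quad
Let $B_1$ be the cyclic covering of $E$ given by the $w_j$. An eigenfunction on
$B_1$ with non-trivial character has the form $f\prod\varphi^{t}$, with
$f\in{\bf C}(E)$, one factor for each relation, and exponents $0\le t<1$ not
all zero. Suppose it is regular away from $O$. On $E$ the zeros of
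$\prod\varphi^t$ have order less than one, so $f$ has no finite poles. The
product has a finite pole, so $f$ has a zero. Thus $f$ has a pole of order at
least two at $O$, and the eigenfunction has a larger pole than $x$. It follows
that on $B_1$, as on $Y_0$, the function $x$ has the least positive pole order.

The affine rings of $B_1$ and $Y_0$ therefore have bases over ${\bf C}[x]$ with
pole orders distinct modulo that of $x$, consisting of $1$ and of functions
with a larger pole than $x$. The two curves have no finite branch value in
common, so the affine ring of $B$ is the tensor product of these rings. Since
the degrees are coprime, the products of basis elements have distinct pole
orders modulo $2n$. Hence $1$ and $x$ span $H^0(2nP)$.

If $f\in H^0(\rho^*\tau)$, then $(x-x(\tau))f\in H^0(2nP)$. So $f$ is a
function on $E$ with at most one simple pole, and it is constant. \quad $\Box$
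\end{enumerate}

Let $u_1,\dots,u_r$ be the following functions on $B$: the functions $x-z$ for
$z\in\Sigma'$; the functions $(x-c)(w_j-1)$, where $c$ is the finite pole of
$\varphi_j$; and, for each $\theta$, a function in $\Qb(E)$ whose divisor is a
positive multiple of $[\theta]-[O]$. They are regular outside $P$, and their
zero divisors $Z_1,\dots,Z_r$ lie over $\Sigma'$. Put $\kappa=\sum\deg Z_i$ and
let $g_0\geq1$ be the genus of $B$.

For $k=2g_0+1$ the differentials of the elements of $H^0(kP)$ generate
$K_B((k+1)P)$. The kernel of this evaluation map has no $H^1$ after twisting by
any line bundle of large degree. So there is $d_0\geq0$ such that
\begin{equation}\label{surj}
H^0(kP)\otimes H^0(L(-kP))\longrightarrow H^0(L\otimes K_B(P)),\qquad
\phi\otimes\omega\mapsto\omega\,d\phi,
\end{equation}
is onto whenever $\deg L\ge d_0$. Set
$$d=2\kappa+6g_0+d_0+12.$$

By \cite{es} there are finite regular graphs of any given degree with
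arbitrarily large girth. Passing to a double cover, we take a $4d$-regular
bipartite graph of girth greater than $8d^2$. We split its edges into $4d$
perfect matchings and give each of the labels $\epsilon_e=1,-1,2,-2$ to the
edges $e$ of $d$ matchings. We select distinct vertices $v_1,\dots,v_r$ on one
side and call them {\em special}.

Let $\Theta\subset E$ be a subgroup of large prime order $M$. For the edges $e$
and vertices $v$ choose distinct non-zero points $\tau_e,\tau_v\in\Theta$, not
lying over $\Sigma'$, with $\tau_v\ne\sum_{e\ni v}\epsilon_e\tau_e$. The
divisors $D_e=\rho^*\tau_e$ and $D_v=\rho^*\tau_v$ are reduced of degree $n$.
They are disjoint from each other and from the $Z_i$. Define
$$R_v=\sum_{e\ni v}\epsilon_eD_e-D_v+Z_v,$$
where $Z_v=Z_i$ if $v=v_i$, and $Z_v=0$ if $v$ is not special.

Choose distinct primes $p_v>4\kappa M$ with $p_v<2p_w$ for all $v,w$. Define
$\sigma_v\in\Theta\setminus\{O\}$ by
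$p_v\sigma_v=\sum_{e\ni v}\epsilon_e\tau_e-\tau_v$, and put
$A_v=\rho^*\sigma_v-nP$. There is a function $f_v$ with
$${\rm div}\,f_v=R_v-(\deg R_v)P-p_vA_v,$$
namely an element of $\Qb(E)$, multiplied by $u_i$ if $v=v_i$. Let $C$ be the
curve obtained from $B$ by adjoining the roots $z_v=f_v^{1/p_v}$. Write $\cQ$
for the union of the supports of the $R_v$, and $I(Q)$ for the set of vertices
$v$ such that $Q$ appears in $R_v$.

\begin{enumerate}
\item[(3)]
{\em The covering $C\to B$ has a cyclic Galois group $G$ of order
$N=\prod p_v$, and there is only one point $\tilde P$ over $P$. The other
branch points are the points $Q\in\cQ$, with ramification index
$N_Q=\prod_{v\in I(Q)}p_v$.}

{\bf Proof.} \quad
By (2), $\deg Z_i\ge2n$, so $\deg R_v=\deg Z_v-n\neq0$. This number and the
non-zero coefficients of $R_v$ are at most $\kappa$ in absolute value, hence
prime to $p_v$. \quad $\Box$
\end{enumerate}

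We write characters of $G$ as $t=(t_v)$, with $t_v=k_v/p_v$ modulo ${\bf Z}$;
this is the character of $\prod z_v^{k_v}$. Orders of eigenfunctions and
eigendifferentials will be measured in a local coordinate of $B$, so they are
rational numbers. Put
$$\alpha_Q(t)=\sum_vt_v\,{\rm ord}_QR_v,\qquad
\beta_Q(t)=\alpha_Q(t)-\lfloor\alpha_Q(t)\rfloor.$$
In character $t$, all orders at $Q$ are congruent to $\beta_Q(t)$ modulo
${\bf Z}$. As $t$ runs over the characters supported on $I(Q)$, the number
$\beta_Q(t)$ takes all the values $0,1/N_Q,\dots,1-1/N_Q$.

\section{Quadratic differentials on $C$}

Let $\cT=H^0(C,2K_C+\tilde P)$. Let $\cN\subset\cT$ be the span of the products
$\omega\,d\phi$, where $\phi$ is a function regular outside $\tilde P$ and both
$\omega$ and $\phi\omega$ are holomorphic $1$-forms. In this section we show
that
\begin{equation}\label{main}
\cT_\chi\subset\cN\qquad\text{for every character }\chi\ne0.
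\end{equation}

Fix $\chi\neq0$, with $0\le\chi_v<1$, and let $U=\{v\mid\chi_v\neq0\}$. Let
$\lambda_Q\in(0,1]$ be congruent to $\alpha_Q(\chi)$. Note that $\lambda_Q<1$
exactly when $I(Q)$ meets $U$. The holomorphic $1$-forms of character $\chi$
are the sections of a line bundle $\Omega$ on $B$, and their least possible
order at $Q$ is $\lambda_Q-1$. Therefore
$$\deg\Omega\ge2g_0-2+\delta,\qquad\text{where}\quad
\delta=\sum_{Q\in\cQ}(1-\lambda_Q).$$

Let us estimate $\delta$. If an edge $e=vw$ with label $1$ meets $U$, then
$D_v$, $D_w$ and $D_e$ contribute to $\delta$ at least $n\chi_v$, $n\chi_w$ and
$n(1-\chi_v-\chi_w)$. Summing over one perfect matching gives
\begin{equation}\label{big}
\delta\ge n|U|/2.
\end{equation}
If $|U|\le4d^2$ we can say more. In this case the edges meeting $U$ form a
forest, since a cycle made of them has length at most $2|U|$. Call an edge $uw$
{\em pendant} if $u\in U$, $w\notin U$ and $w$ has no other neighbor in $U$.
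Let $\nu$ be the number of the other edges meeting $U$, and $\nu'$ the number
of their ends outside $U$. Then $2\nu'\le\nu\le|U|+\nu'$, so $\nu\le2|U|$. For
$u\in U$, the fractional parts of $-\epsilon_e\chi_u$ over all $e\ni u$ add up
to $2d$. On a pendant edge this fractional part is $1-\lambda_Q$. Hence
\begin{equation}\label{small}
\delta\ge n(2d-4)|U|\qquad\text{if }|U|\le4d^2.
\end{equation}

A quadratic differential of order $o$ at $Q$ has order $N_Q(o+2)-2$ on $C$.
Thus
$$\cT_\chi=H^0\Big(\Omega\otimes K_B\big(P+\sum_{Q\in\cQ_\chi}Q\big)\Big),
\qquad \cQ_\chi=\{Q\in\cQ\mid\lambda_Q\ge2/N_Q\}.$$
Its elements have residues in the fibers of $\Omega$ at the points of
$\cQ_\chi$. By (\ref{big}) and (\ref{small}) we always have
$\deg\Omega\ge d_0$, so by (\ref{surj}) the elements without residues at these
points belong to $\cN$. Say that $Q$ is {\em reached} if some element of
$\cN\cap\cT_\chi$ has a non-zero residue at $Q$ and at no other point of $\cQ$.
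It remains to prove that every point of $\cQ_\chi$ is reached.

Say that a character $t$ {\em blocks} $Q$ if $\beta_Q(t)\ge\lambda_Q$. This can
only happen if $I(Q)$ meets both $U$ and the support of $t$.

\begin{enumerate}
\item[(4)]
{\em Let $Q_0\in\cQ$, and let $F\subset\cQ\setminus\{Q_0\}$ satisfy
$|F|+6g_0+2\le\delta$. Take at most three characters $t^i$ which block only
points of $F$, and a linear combination $\eta_Q=\sum c_i\beta_Q(t^i)$ with
$\eta_{Q_0}\neq0$. If every $Q\notin F\cup\{Q_0\}$ with $\eta_Q\ne0$ is
reached, then so is $Q_0$.}

{\bf Proof.} \quad
The eigenfunctions of character $t^i$ which are regular outside $\tilde P$, and
have a pole of bounded order there, are the sections of a line bundle on $B$.
Choose the bound so that this bundle has degree $2g_0$ and hence no base
points. A general section $\phi_i$ has order exactly $\beta_Q(t^i)$ at every
$Q\in\cQ$, a pole at $P$, and a divisor $H_i$ of $2g_0$ further zeros.

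The bundle $\Omega(-F-\sum H_i)$ has degree at least $2g_0$, so it has a
section $\psi$ with $\psi(Q_0)\neq0$. The form $\psi/\phi_i$ has order greater
than $-1$ everywhere, because $\psi$ vanishes on $H_i$ and at the blocked
points. It is therefore holomorphic on $C$, and $\psi\,d\phi_i/\phi_i\in\cN$.
The residue of $\sum c_i\psi\,d\phi_i/\phi_i$ at $Q$ is $\eta_Q\psi(Q)$. It is
zero on $F$ and non-zero at $Q_0$, and at the reached points it can be
subtracted off. \quad $\Box$

\item[(5)]
{\em If $|U|>4d^2$, every $Q_0\in\cQ_\chi$ is reached.}

{\bf Proof.} \quad
Take $t$ supported on $I(Q_0)$ with $\beta_{Q_0}(t)=1/N_{Q_0}<\lambda_{Q_0}$.
Let $F$ consist of the other points appearing in the $R_v$ with $v\in I(Q_0)$.
Since $|I(Q_0)|\le\kappa$, we have $|F|\le\kappa(4d+2)n$. By the choice of $d$
and (\ref{big}), $|F|+6g_0+2\le2d^2n\le\delta$, and (4) applies. \quad $\Box$

\item[(6)]
{\em If $|U|\le4d^2$, every $Q_0\in\cQ_\chi$ is reached.}

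{\bf Proof.} \quad
Call a pendant edge $e=uw$ {\em good} if its outer end $w$ is not special and
$\lambda_Q\neq1/p_u$ on $D_e$. In that case $\lambda_Q\ge2/p_u>1/p_w$. The four
labels are distinct modulo $p_u$, so at most $d$ pendant edges at $u$ have
$\lambda_Q=1/p_u$. At most $\kappa$ pendant edges have a special outer end.

Let $F_0$ consist of the points of the $Z_i$, of the $D_u$ with $u\in U$, and
of the $D_e$ such that $e$ meets $U$ and is not good. Then
$|F_0|\le\kappa+n\kappa+n(d+3)|U|$, so (\ref{small}) and the choice of $d$ give
$$|F_0|+3n+6g_0+2\le\delta.$$
A blocked point lies in $F_0$ or in some $D_e$ with $e$ good. A vertex outside
$U$ lies on at most one good edge. We now apply (4) in three rounds.

First let $Q_0\in D_e$, where $e=vw$ does not meet $U$. Take $t^1$ supported at
$v$ and $t^2$ supported at $w$, both with $\beta_{Q_0}>\frac12$. Then
$$\eta_Q=\beta_Q(t^1)+\beta_Q(t^2)-\beta_Q(t^1+t^2)$$
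is $1$ on $D_e$ and $0$ elsewhere. For $F$ take $F_0$, the other points of
$D_e$, and the divisors of the good edges at $v$ and $w$.

Next let $w\notin U$, and let $Q_0$ lie in $D_w$ or in the divisor of the good
edge at $w$, if there is one. Take $t$ supported at $w$ with
$\beta_{Q_0}(t)=1/p_w<\lambda_{Q_0}$. For $F$ take $F_0$ and the other points
of these divisors. The remaining points with $\beta_Q(t)\neq0$ were reached in
the first round. Now all points outside $F_0$ are reached.

Finally let $Q_0\in F_0\cap\cQ_\chi$. Choose $t$ on $I(Q_0)$ so that
$\beta_{Q_0}(t)=1/N_{Q_0}$. The outer ends of the good edges are distinct and
do not belong to $I(Q_0)$. For each good edge $e=uw$ we can therefore choose
$t_w$ so that $\beta_Q(t)<1/p_w$ on $D_e$. Then $t$ blocks only points of
$F=F_0\setminus\{Q_0\}$, and $Q_0$ is reached. \quad $\Box$
\end{enumerate}

This proves (\ref{main}).

\section{Deformations of $(C,\tilde P)$}

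Let $S$ be the semigroup of $(C,\tilde P)$. Let $W$ be the reduced germ, in the
Kuranishi space of $(C,\tilde P)$, of the pointed curves $(C_s,\tilde P_s)$
with semigroup $S$. We represent it by a small connected space, with
$C_0=C$. The group $G$ acts on $W$ and on the family over it.

\begin{enumerate}
\item[(7)]
{\em The group $G$ acts trivially on $W$.}

{\bf Proof.} \quad
We use the usual Petri map calculation (see \cite[Ch.~XXI]{acg}). A Zariski
tangent vector to $W$ is represented by a vector field $\vartheta$ on a
punctured disc around $\tilde P$, and it pairs with $\cT$ by residues. Let
$\phi$ be regular outside $\tilde P$, with a pole of order $k$. As
$h^0(k\tilde P_s)$ is constant on $W$, the function $\phi$ extends to the
family by Grauert's theorem. So there is $\phi_1$, regular outside $\tilde P$,
such that $\phi_1+\vartheta(\phi)$ has a pole of order at most $k$. If $\omega$
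and $\phi\omega$ are holomorphic, then
$${\rm Res}_{\tilde P}\,\vartheta(\phi)\,\omega
=-{\rm Res}_{\tilde P}\,\phi_1\omega=0.$$
Thus the tangent space of $W$ annihilates $\cN$, and by (\ref{main}) it
consists of invariant vectors. A finite group which acts trivially on the
Zariski tangent space of a complex germ acts trivially on the germ.
\quad $\Box$
\end{enumerate}

We obtain a family of curves $B_s=C_s/G$, with branch points $P_s$ and $Q_s$
for $Q\in\cQ$, and with constant local monodromy. A rational divisor $D$
supported on $\cQ$ moves to a divisor $D_s$. Say that $D$ {\em persists} if
$D_s-(\deg D)P_s$ has a non-zero principal multiple for every $s$. These
divisors form a vector space over ${\bf Q}$. The Jacobians of the $B_s$ are all
identified with $H_1(B,{\bf R}/{\bf Z})$, where a continuously varying torsion
point is constant. In particular, if an integral divisor $D$ persists and
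$D-(\deg D)P$ is principal, then so is $D_s-(\deg D)P_s$.

\begin{enumerate}
\item[(8)]
{\em All the divisors $D_e$, $D_v$ and $Z_i$ persist.}

{\bf Proof.} \quad
Put $\beta(t)=\sum\beta_Q(t)Q$, and call $t$ {\em admissible} if some
eigenfunction of character $t$ has divisor $\beta(t)-\deg\beta(t)\,P$. In that
case $N\deg\beta(t)\in S$, so each $C_s$ carries an eigenfunction with this
pole order and no other poles. Its character is determined by the pole order
modulo $N$, hence it is $t$. Its order at $Q_s$ is then at least $\beta_Q(t)$,
and comparing degrees we find its whole divisor. Taking the $N$-th power, we
see that $\beta(t)$ persists.

Now let $t_v=k_v/p_v$ with $k_v\in{\bf Z}$. The divisor of $\prod z_v^{k_v}$
shows that $t$ is admissible if
$$\sum_Q\lfloor\alpha_Q(t)\rfloor(Q-P)-\sum_vk_vA_v$$
is principal. If the integer parts vanish on the $Z_i$, this is the pull-back
of a divisor of degree zero supported on $\Theta$. Since $\sigma_v$ generates
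$\Theta$, any $M$ consecutive values of one coordinate $k_v$ then include an
admissible one, provided the integer parts do not change. Below we always have
$|k_v|\le2M$ and $|\alpha_Q(t)|<1$, so these parts depend only on signs.

Take $t$ supported at $v$, with $1\le k_v\le2M$. Then $\beta(t)=t_vR_v+J_v$,
where
$$J_v=D_v+\sum_{e\ni v,\ \epsilon_e<0}D_e.$$
There are two admissible values of $k_v$, so $R_v$ and $J_v$ persist.

Now write an edge as $e=vw$ with $w$ not special, and take $t$ supported on
$\{v,w\}$. There is an admissible $t$ with $k_w=-1$ and $2\le k_v\le M+1$, and
another one with $k_w=-2M$ and $1\le k_v\le M$. The sum $t_v+t_w$ is positive
for the first and negative for the second. All other signs agree, so the two
divisors $\beta(t)-t_vR_v-t_wR_w$ differ by $\pm D_e$. Hence $D_e$ persists.
From $J_v$ we now get $D_v$, and from $R_{v_i}$ we get $Z_i$. \quad $\Box$

\item[(9)]
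{\em One has $\dim W\le m$.}

{\bf Proof.} \quad
By (8) the divisors of the $u_i$ remain principal. Together with (2) and
semicontinuity, this gives $h^0(2nP_s)=2$. So $x$ extends to a holomorphic
family of functions $x_s$, and the fiber of $x$ over $z\in\Sigma'$ moves, with
its multiplicities, to a fiber $x_s=\iota_s(z)$. We normalize $x_s$ so that
$\iota_s$ fixes $0$ and $1$.

The set $\Sigma'$ contains all finite branch values of $x$ on $B$, so by the
Riemann--Hurwitz formula $x_s$ has no further ramification. The coverings $x_s$
thus have constant monodromy, and the intermediate coverings deform with them.
In particular $B_s$ maps onto the curves
$$y^2=x(x-1)(x-\iota_s(-1))\qquad\text{and}\qquad
w^{q_j}=\frac{(x-\iota_sa)(x-\iota_sb)}{\gamma\,(x-\iota_sc)}.$$
The second curve has positive genus, and $w$ has degree two on it. For $s=0$,
by (\ref{phi}), the fiber $w=1$ is a sum $T'+T''$ of points over $a'$ and $b'$.
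These move to points $T'_s,T''_s$ over $\iota_sa'$ and $\iota_sb'$. The divisor
of $w_j-1$ remains principal on $B_s$. Pushing it forward, we find that
$T'_s+T''_s-(w)_\infty$ is a torsion class, which is zero by continuity. Hence
$T'_s+T''_s$ is a fiber of $w$, and this implies
$$(\iota_sa'-\iota_sc)(\iota_sb'-\iota_sc)
=(\iota_sa-\iota_sc)(\iota_sb-\iota_sc).$$
The same holds for $a''$ and $b''$, so $\iota_s$ is a solution of our list.

By (1), $\iota_s(-1)=-1$, so $\rho$ deforms to $\rho_s:B_s\to E$. The point of
$E$ over $\iota_sa$ which is near $\theta$ is a torsion point, because
$\rho^*\theta$ persists. Therefore $\iota_sa=a$, and $\iota_sb$ is determined
by $\iota_s|_\Sigma$. By (8) and continuity, $(D_e)_s$ is linearly equivalent
to $\rho_s^*\tau_e$, so the two are equal by (2) and semicontinuity. The same
applies to $D_v$.

It follows from (1) that $\iota_s(\xi_1),\dots,\iota_s(\xi_m)$ determine $B_s$
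together with the branch points of $C_s\to B_s$. They determine
$(C_s,\tilde P_s)$ up to finitely many choices. So they define a holomorphic
map $W\to{\bf C}^m$ with finite fibers. \quad $\Box$
\end{enumerate}

The Kuranishi space is finite over a neighborhood of $(C,\tilde P)$ in
$M_{g,1}$, so we have obtained
\begin{equation}\label{dim}
\dim_{(C,\tilde P)}M^S\le m.
\end{equation}

\section{Field of moduli of $(C,\tilde P)$}

For any pointed curve $(C,\tilde P)$ with semigroup $S$, let $V$ be the
smallest closed subvariety of $M_{g,1}$ which is defined over $\Qb$ and
contains it. Then $V$ is irreducible and $\Qb(V)\subset{\bf C}$ is the field of
moduli over $\Qb$. An automorphism of ${\bf C}$ over $\Qb$ fixes this field
exactly when it preserves the isomorphism class of $(C,\tilde P)$. Since $M^S$
is locally closed and defined over ${\bf Q}$, it contains an open neighborhood
of $(C,\tilde P)$ in $V$. Thus
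\begin{equation}\label{low}
\dim_{(C,\tilde P)}M^S\ge\dim V.
\end{equation}

\medskip\noindent
{\bf Proof of Theorem 1.} \quad
The components of $M^S$ are defined over $\Qb$. Conversely, let $X$ be an
irreducible variety over $\Qb$. Embed $K=\Qb(X)$ in ${\bf C}$ and carry out the
construction with $Y_0={\bf P}^1$. All our equations have coefficients in $K$,
so $\Qb(V)\subset K$.

Suppose that an automorphism $\sigma$ of ${\bf C}$ over $\Qb$ preserves the
class of $(C,\tilde P)$. The automorphism group of a pointed curve of positive
genus is cyclic, so it has at most one subgroup of each order. Therefore an
isomorphism with the conjugate pointed curve descends to $B\to B^\sigma$, and
then to an automorphism of $(E,O)$. The latter sends $x$ to $\pm x$.

Let $z\in\Sigma$ be transcendental, and let $v$ be the special vertex attached
to $x-z$. At the points of $B$ whose ramification index in $C$ is divisible by
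$p_v$, the only transcendental value of $x$ is $z$. On $B^\sigma$ the
corresponding value is $\sigma(z)$. Hence $\sigma(z)=\pm z$, with a sign
independent of $z$. If $m>0$, the elements $\xi_1$ and $1-\xi_1$ show that the
sign is positive. So $\sigma$ fixes $\Sigma$, which generates $K$.

This proves $\Qb(V)=K$. By (\ref{dim}), $V\cap M^S$ is an irreducible component
of $M^S$, and it is birational to $X$. The genus tends to infinity with the
primes $p_v$. \quad $\Box$

\medskip\noindent
{\bf Proof of Theorem 2.} \quad
Let $\mu$ be the transcendence degree in question. Suppose that $C$ covers $Y$.
The conjugates of $Y$ under the automorphisms of ${\bf C}$ over $\Qb(V)$ are
all covered by $C$. They fall into countably many isomorphism classes, by the
de Franchis--Severi theorem in genus at least two, and because an abelian
variety has countably many elliptic quotients in genus one. So the field of
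moduli of $Y$ is algebraic over $\Qb(V)$, and (\ref{low}) gives
$\dim_{(C,\tilde P)}M^S\ge\mu$.

For the opposite inequality, define $Y$ over an algebraically closed field of
transcendence degree $\mu$. Over that field choose a function $f$ on $Y$ with
simple zeros and a single pole, of odd order $\ell$. Let $Y_0$ be the covering
$x^q=f$, where $q>\ell$ is prime. Its functions regular outside the pole are
the sums $\sum_{j<q}f_jx^j$, with $f_j$ regular on $Y$ outside the pole. Hence
the least positive pole order is $\ell$. After adding an integer to $x$,
condition $(*)$ holds for the field $K$ generated over $\Qb$ by the finite
branch values. Here $m\le\mu$, and we conclude by (\ref{dim}). \quad $\Box$

\medskip
Observe that ${\rm Gal}(\Qb/{\bf Q})$ permutes the components of each $M^S$.
Theorem~1, applied to elliptic curves, shows that its action on the set of all
these components is faithful. Serre \cite{serre} constructed conjugate smooth
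projective varieties over $\Qb$ with non-isomorphic fundamental groups. Applied
to one of them, the theorem gives a stratum with two conjugate components whose
smooth projective models have different fundamental groups.

\end{document}
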